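# Pseudo-$q$-traces without $C_2$-cofiniteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gui and Zhang proved that, for an $\mathbb N$-graded $C_2$-cofinite vertex operator algebra, pseudo-$q$-traces identify the symmetric linear functionals on the endomorphism algebra of a projective generator with the vacuum torus conformal blocks. We prove this for every quasi-lisse conformal vertex superalgebra, with no semisimplicity assumption. We also allow twisting by two commuting automorphisms of finite order and the insertion of a module. The main step is a classification of formal torus one-point functions that needs no finiteness condition.

## 1. Introduction

### Known results

Zhu [Z] proved that the torus conformal blocks of a rational $C_2$-cofinite vertex operator algebra (VOA) are spanned by traces. Twisted and super versions are due to Dong–Li–Mason [DLM] and van Ekeren [vE]. Miyamoto [M] removed rationality by introducing pseudotraces. Arike–Nagatomo [AN] recast these as Hattori–Stallings traces, and Huang [H2] treated intertwining operators.

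The sharpest result of this kind was conjectured by Gainutdinov–Runkel [GR] and proved by Gui–Zhang [GZ]. If $V$ is an $\mathbb N$-graded $C_2$-cofinite VOA and $G$ is a projective generator of its module category, then
$$\phi\mapsto \operatorname{Tr}^\phi\big(Y_G(-,1)q^{L_0}\big)$$
is an isomorphism from the space $\operatorname{SLF}(\operatorname{End}_V(G)^{\rm op})$ of symmetric linear functionals onto the space of vacuum torus blocks. Steffen [St] gave another proof under additional hypotheses. All these theorems assume $C_2$-cofiniteness.

The larger class of *quasi-lisse* vertex algebras contains all admissible affine VOAs, and conjecturally the vertex algebras of four-dimensional $\mathcal N=2$ superconformal field theories [BR]. For this class, Arakawa–Kawasetsu [AK] proved finiteness results and convergence of ordinary characters; Hao Li [Li2] treated the twisted and super cases. Arakawa–van Ekeren–Li [AEL] recently proved that charged traces span the blocks twisted by a generic line bundle, assuming a semisimplicity condition called stable rationality. They raise the problem of describing conformal blocks by traces for the whole quasi-lisse class.

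### What is new

The basic case of our main result is the following.

> **Theorem.** Let $V$ be a quasi-lisse VOA. Its category of positive-energy modules has a finitely generated projective generator. For every such $G$ and every $\tau$ in the upper half plane, the pseudo-$q$-trace converges and gives an isomorphism from $\operatorname{SLF}(\operatorname{End}_V(G)^{\rm op})$ onto the space of vacuum conformal blocks on $\mathbb C/(\mathbb Z+\tau\mathbb Z)$.

This contains the theorem of [GZ] (see §8). The algebra $\operatorname{End}_V(G)$ and the weight spaces of $G$ may now be infinite-dimensional, and an example in §8 shows that grading-restricted modules do not suffice.

Theorem 1 below is the full statement, with superalgebras, twisted sectors, a module insertion and modular invariance. To my knowledge its twisted case is new even for $C_2$-cofinite VOAs. Theorem 2 classifies formal one-point functions for arbitrary conformal vertex superalgebras with lower-bounded grading. In that generality we make no convergence claim.

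We do not use the sewing-factorization theorem. The proof combines Zhu's recursion with a twisted super form of Haisheng Li's regular representation [Li1], which we prove in §3. The algebra $\mathcal A$ of §5 is a variant of constructions in [DJ, MNT, H2, GZ].

## 2. Definitions and main theorems

### 2.1 Vertex algebras and conformal blocks

Throughout, $V=\bigoplus_{n\in\frac12\mathbb Z}V_n$ is a conformal vertex superalgebra with conformal vector $\omega$, central charge $c$, and $V_n=0$ for $n\ll0$. Let $W$ be an untwisted $V$-module that is a direct sum of generalized $L_0$-eigenspaces, with the real parts of the weights bounded below.

Let $C_2(W)$ be the span of all $a_{(-2)}w$. Then $R_V=V/C_2(V)$ is a Poisson superalgebra and $W/C_2(W)$ is a Poisson module. We call $V$ **quasi-lisse** if $R_V$ is finitely generated and its reduced spectrum has finitely many symplectic leaves. We call $W$ **finitely strongly generated** if $W/C_2(W)$ is finitely generated over $R_V$.

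Fix commuting automorphisms $g,h$ of $(V,\omega)$ of finite order, and let $T$ be the order of $g$. Call $a\in V$ *homogeneous* if it has a parity $|a|$ and
$$ga=e^{2\pi i\epsilon}a\quad(0<\epsilon\le1),\qquad ha=\mu a.$$
Put $\delta=1$ if $\epsilon=\mu=1$, and $\delta=0$ otherwise. The symbols $\epsilon,\mu,\delta$ always refer to $a$. Formulas are extended linearly from homogeneous elements.

Set
$$Y[a,t]=Y(e^{tL_0}a,e^t-1)=\sum_n a[n]t^{-n-1}.$$
By Zhu's change of variables [Z, vE], these operators make $V$ a conformal vertex superalgebra, with conformal vector $\tilde\omega=\omega-\frac c{24}\mathbf 1$, and make $W$ a module over it. Write $L[n]=\tilde\omega[n+1]$. For $a,w$ of definite weights, $a[n]w=a_{(n)}w+(\text{terms of lower weight})$. For $f\in\mathbb C((t))$ put
$$a*_fw=\operatorname{Res}_t f(t)Y[a,t]w .$$

Let $\operatorname{Im}\tau>0$, $\log q=2\pi i\tau$ and $\Lambda=2\pi i(\mathbb Z+\tau\mathbb Z)$. A *test function for $a$* is a meromorphic function $f$ on $\mathbb C$, with poles only in $\Lambda$, such that
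$$f(t+2\pi i)=e^{2\pi i\epsilon}f(t),\qquad f(t+2\pi i\tau)=\mu f(t).$$
The space of **conformal blocks** $\operatorname{Bl}_\tau(W;g,h)$ consists of the linear functionals on $W$ that kill $a*_fw$ for all $a$, all $w$, and all test functions $f$ for $a$. For $W=V$ and $g=h=1$ this is the usual space of vacuum torus blocks, denoted $\mathscr T^*_{\mathfrak T_{1,q}}(V)$ in [GZ].

### 2.2 Modules and intertwining maps

Let $\mathcal F_\epsilon=z^\epsilon\,\mathbb C[z^{\pm1},(z-1)^{-1}]$, embedded in $\mathbb C((t))$ by $z=e^t$. Write $f^0_k$ and $f^\infty_k$ for the coefficients of $z^k$ in the expansions of $f$ at $z=0$ and $z=\infty$.

A **$g$-module** is a superspace $M$ with operators $J_k(a)$ of parity $|a|$, linear in $a$ and zero unless $k\in\epsilon+\mathbb Z$. We require $J_k(a)m=0$ for $k\gg0$, $J_k(\mathbf 1)=\delta_{k,0}$, and, for $f\in\mathcal F_\epsilon$,
$$J_l(a*_fb)=\sum_kf_k^\infty J_k(a)J_{l-k}(b)-(-1)^{|a||b|}\sum_kf^0_kJ_{l-k}(b)J_k(a).\tag{1}$$
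With $J_k(a)=a_{(\operatorname{wt}a-1+k)}$ and $f=z^r(z-1)^n$, this is the twisted Borcherds identity. So $g$-modules are the usual weak twisted modules, with the twist read off from $Y(z^{L_0}a,z)$. We have $L_0=J_0(\omega)$ and $[L_0,J_k(a)]=-kJ_k(a)$.

A *right* $g$-module is defined by the same relations, with the operators acting on the right and $mJ_k(a)=0$ for $k\ll0$.

A $g$-module has **positive energy** if it is a direct sum of generalized $L_0$-eigenspaces $M_\lambda$, its weights lie in finitely many sets $\lambda_i+\frac1T\mathbb N$, and $(L_0-\lambda)^rM_\lambda=0$ for some $r$ independent of $\lambda$. The $M_\lambda$ may be infinite-dimensional. These modules form the category $\mathcal O_g$. We write $\operatorname{Hom}_V$ for the superspace of all linear maps commuting with the $J_k(a)$.

For $M,N\in\mathcal O_g$, an **$h$-intertwining map** from $M$ to $N$ is a family of operators $I(w)_{\lambda\nu}:M_\nu\to N_\lambda$, linear in $w\in W$ and of parity $|w|$, such that for $f\in\mathcal F_\epsilon$,
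$$I(a*_fw)=\mu\sum_kf_k^\infty J_k(a)I(w)-(-1)^{|a||w|}\sum_kf^0_kI(w)J_k(a).\tag{2}$$
In each matrix entry the sums are finite. For $W=V$ and $h=1$, an example is $Y_M(b,1)=\sum_kJ_k(b)$. The target of a universal $h$-intertwining map from $M$ is denoted $W\boxtimes_hM$.

**Lemma 1.** (a) Given $a$, $k\in\epsilon+\mathbb Z$ and $\lambda,\nu$, there are $f_1,f_2\in\mathcal F_\epsilon$ with
$$J_k(a)I(w)_{\lambda+k,\nu}=I(a*_{f_1}w)_{\lambda\nu},\qquad I(w)_{\lambda,\nu-k}J_k(a)=(-1)^{|a||w|}I(a*_{f_2}w)_{\lambda\nu}.$$
They depend on $I,M,N$ only through a lower bound for the weights.

(b) In a left or right $g$-module, the submodule generated by a vector is spanned by its images under single operators $J_k(a)$.

*Proof.* For any $n$, the Chinese remainder theorem gives a polynomial $\theta$ in $(z-1)^{-1}$ with $\theta=1+O(z^{-n})$ at $\infty$ and $\theta=O(z^n)$ at $0$. In a given entry of (2), the terms of the first sum vanish for very negative indices and those of the second for very positive indices. So for large $n$ we may take $f_1=\mu^{-1}z^k\theta$ and $f_2=z^k(\theta-1)$. In the same way, (1) shows that $J_k(a)J_l(b)$ and $J_{k+l}(a*_{z^k\theta}b)$ agree on a given vector for large $n$. ∎

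### 2.3 The quasi-lisse theorem

A **projective generator** is a finitely generated projective $G\in\mathcal O_g$ such that every object is a quotient of a sum of copies of $G$ and its parity shift. Put
$$B=\operatorname{End}_V(G)^{\rm op},\qquad E=\operatorname{Hom}_V(G,W\boxtimes_hG).$$
Then $E$ is a $B$-bimodule. Let $\operatorname{SLF}_B(E)=(E/[B,E])^*$, where brackets denote supercommutators.

Suppose $G_\lambda$ is a finitely generated projective right $B$-module, with homogeneous dual basis $(u_i,\alpha_i)$. For $\phi\in\operatorname{SLF}_B(E)$, the pseudotrace of a $B$-linear map $x:G_\lambda\to G_\lambda\otimes_BE$ is
$$\operatorname{Tr}^\phi(x)=\sum_i(-1)^{|u_i|(|x|+1)}\phi\big((\alpha_i\otimes1)(xu_i)\big).\tag{3}$$
When everything is even and $E=B$, this is the pseudotrace of [AN, GR, GZ].

**Theorem 1.** *Let $V$ be quasi-lisse and $W$ finitely strongly generated.*

1. *$\mathcal O_g$ has a projective generator. For every projective generator $G$, a universal $h$-intertwining map $I_G$ from $G$ exists, $W\boxtimes_hG\cong G\otimes_BE$, and each $G_\lambda$ is finitely generated and projective over $B$. If $W=V$ and $h=1$, then $E=B$ and $I_G=Y_G(-,1)$.*
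2. *For every $\tau$, the series*
$$S_\phi(w,\tau)=\sum_\lambda\operatorname{Tr}^\phi\big(I_G(w)_{\lambda\lambda}\,q^{L_0-c/24}\big)$$
*converges absolutely, and $\phi\mapsto S_\phi(-,\tau)$ is an isomorphism of finite-dimensional spaces*
$$\operatorname{SLF}_B(E)\xrightarrow{\ \sim\ }\operatorname{Bl}_\tau(W;g,h).$$
3. *Let $\gamma=\left(\begin{smallmatrix}\gamma_1&\gamma_2\\ \gamma_3&\gamma_4\end{smallmatrix}\right)\in SL_2(\mathbb Z)$ and $\varrho=\gamma_3\tau+\gamma_4$, and fix a branch of $\log\varrho$. If $S$ is such a pseudo-$q$-trace for the pair $(g^{\gamma_4}h^{\gamma_3},g^{\gamma_2}h^{\gamma_1})$, then $S(\varrho^{-L[0]}w,\gamma\tau)$ is one for $(g,h)$.*

### 2.4 The formal theorem

We use a twisted Weierstrass function, as in [Z, DLM]. With $k$ ranging over $\epsilon+\mathbb Z$, set
$$P=\frac{z^{1-\epsilon}}{z-1}+\kappa+\sum_{k>0}\frac{\mu^{-1}q^k}{1-\mu^{-1}q^k}z^{-k}-\sum_{k<0}\frac{\mu q^{-k}}{1-\mu q^{-k}}z^{-k}.$$
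Here $\kappa=(1-\mu^{-1})^{-1}$ if $\epsilon=1$ and $\mu\neq1$, and $\kappa=0$ otherwise. The coefficient of $q^n$ in $P$ lies in $\mathcal F_{-\epsilon}$, and it is $O(z^{-n})$ at $0$ and $O(z^n)$ at $\infty$. Expanding coefficientwise gives
$$P^\infty_{-k}-P^0_{-k}=1,\qquad P^\infty_{-k}=\mu q^{-k}P^0_{-k},\tag{4}$$
except that for $k=0$ and $\delta=1$ the second equation is replaced by $P_0^\infty=0$.

The two sums converge for $|q|<|z|<|q|^{-1}$, and (4) gives $P(t+2\pi i\tau)=\mu^{-1}P(t)-\delta$. Hence $Z(t):=-P(-t)=t^{-1}+O(1)$ is meromorphic, has poles only in $\Lambda$, and satisfies
$$Z(t+2\pi i)=e^{2\pi i\epsilon}Z(t),\qquad Z(t+2\pi i\tau)=\mu Z(t)-\delta.\tag{5}$$
Its Laurent coefficients at $0$ lie in the ring $\mathcal K$ of holomorphic functions of $q^{1/T}$ on the unit disc.

The *basic* test functions for $a$ are the derivatives $Z^{(n)}$ with $n\ge\delta$, together with $1$ if $\delta=1$. They span all test functions: subtract the polar part and apply Liouville's theorem, noting that the residue vanishes if $\delta=1$.

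Let $\zeta$ denote $Z$ in the case $\epsilon=\mu=1$, and put $Dw=\tilde\omega*_\zeta w$. A **formal one-point function** is a formal series
$$S=\sum_{\lambda\in\Sigma}\ \sum_{0\le j<r}S_{\lambda,j}\,q^{\lambda-c/24}\frac{(\log q)^j}{j!},\qquad S_{\lambda,j}\in W^*,\tag{6}$$
where $\Sigma$ is a finite union of sets $\lambda_i+\frac1T\mathbb N$, such that
$$S(a*_fw)=0\ \text{ for all basic }f,\qquad q\partial_qS(w)=S(Dw).\tag{7}$$
These are Zhu's conditions.

For an $h$-intertwining map $I$, put $\mathcal X(I)=\bigoplus_{\lambda,\nu}I(W)_{\lambda\nu}$. By Lemma 1 this space is stable under left and right multiplication by the $J_k(a)$. A **trace** of $I$ is a functional $\psi$ on $\mathcal X(I)$ that vanishes on the summands with $\lambda\ne\nu$ and satisfies $\psi(J_k(a)x)=(-1)^{|a||x|}\psi(xJ_k(a))$.

**Theorem 2.** *For arbitrary $V$ and $W$ as in §2.1, the formal one-point functions are exactly the series*
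$$S_{I,\psi}(w)=\sum_\lambda\psi\big(I(w)_{\lambda\lambda}\,q^{L_0-c/24}\big),$$
*where $I$ is an $h$-intertwining map between positive-energy $g$-modules and $\psi$ is a trace of $I$. For fixed $I$, the map $\psi\mapsto S_{I,\psi}$ is injective.*

## 3. Rational functionals

Call $\alpha\in W^*$ **rational** if for each homogeneous $a$ there is a number $K_a$ with the following property. For every $w$, the series $\alpha(Y[a,t]w)$ is an element $F_\alpha(a,w)$ of $\mathcal F_{-\epsilon}$ that is $O(z^{-K_a})$ at $0$ and $O(z^{K_a})$ at $\infty$.

Let $\mathcal D$ be the space of rational functionals. Define functionals $J_k(a)\alpha$ and $\alpha J_k(a)$ by
$$F_\alpha(a,w)^0_{-k}=(-1)^{|a||w|}(J_k(a)\alpha)(w),\qquad F_\alpha(a,w)^\infty_{-k}=\mu\,(\alpha J_k(a))(w).\tag{8}$$
For $f\in\mathcal F_\epsilon$ and $F\in\mathcal F_{-\epsilon}$, the residue theorem for $fF\,dz/z$ reads
$$\operatorname{Res}_t fF=\sum_k\big(f_k^\infty F^\infty_{-k}-f^0_kF^0_{-k}\big).\tag{9}$$
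Therefore
$$\alpha(a*_fw)=\mu\sum_kf_k^\infty(\alpha J_k(a))(w)-(-1)^{|a||w|}\sum_kf_k^0(J_k(a)\alpha)(w).\tag{10}$$

**Proposition 2.** *Formula (8) defines commuting left and right $g$-module structures on $\mathcal D$.*

*Proof.* The factor $\mu$ only twists the right action by an automorphism, so assume $h=1$. The vacuum and truncation axioms are clear.

*Step 1: three-point functions.* Fix homogeneous $a,b,w$, and put $y=e^s$, $z=e^t$. Let $n$ be a locality order for $Y[a,s]$ and $Y[b,t]$, chosen independently of $w$. Choose $m\geq0$ with $a[j]w=b[j]w=0$ for $j\ge m$, and put $\Delta=(y-z)^n(y-1)^m(z-1)^m$. By locality,
$$H:=\Delta\,\alpha(Y[a,s]Y[b,t]w)=(-1)^{|a||b|}\Delta\,\alpha(Y[b,t]Y[a,s]w)\in\mathbb C[[s,t]].$$

By the first expression, the coefficient of each power of $t$ in $H$ is an element of $\mathcal F_{-\epsilon}$ in the variable $y$, with no pole at $y=1$. It therefore lies in the finite-dimensional space $U_a$ spanned by the $y^i$ with $i\in-\epsilon+\mathbb Z$ and $-K_a\le i\le K_a+n+m$. The second expression gives the analogous statement in $z$. Hence
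$$H\in(U_a\otimes\mathbb C[[t]])\cap(\mathbb C[[s]]\otimes U_b)=U_a\otimes U_b.$$
Thus $\Phi(y,z)=H/\Delta$ is a rational function times fractional powers of $y$ and $z$.

*Step 2: the operators preserve $\mathcal D$.* Expanding $\Phi$ in $y$ at $0$ or $\infty$ commutes with expanding it in $t$ at $0$, since $y-z$ and $y-1$ have no zeros near $(y,z)=(0,1)$ or $(\infty,1)$. So, up to sign, $(J_k(a)\alpha)(Y[b,t]w)$ is the coefficient of $y^{-k}$ in the expansion of $\Phi$ at $y=0$. Likewise $(\alpha J_k(a))(Y[b,t]w)$ is the coefficient at $y=\infty$.

As functions of $z$, these coefficients have singularities only at $0,1,\infty$. Only the first $K_a+|k|+1$ terms in the expansion of $(y-z)^{-n}$ can contribute. Their pole orders at $0$ and $\infty$ are therefore at most $K_a+K_b+n+|k|$, which does not depend on $w$. So $J_k(a)\alpha$ and $\alpha J_k(a)$ are rational.

*Step 3: the relations.* Put $\sigma=(-1)^{(|a|+|b|)|w|}$. Applying (8) twice gives the coefficient of $y^{-k}z^{-l}$ in each expansion of $\Phi$:

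$$\begin{array}{ll}
|z|<|y|<1: & \sigma\,(J_k(a)J_l(b)\alpha)(w),\\
|y|<|z|<1: & \sigma(-1)^{|a||b|}(J_l(b)J_k(a)\alpha)(w),\\
1<|z|<|y|: & (\alpha J_k(a)J_l(b))(w),\\
1<|y|<|z|: & (-1)^{|a||b|}(\alpha J_l(b)J_k(a))(w).
\end{array}$$

In the region $|z|<1<|y|$ we may expand in either order. The two orders give $(-1)^{|b||w|}$ times the values at $w$ of $J_l(b)(\alpha J_k(a))$ and $(J_l(b)\alpha)J_k(a)$. So the two actions commute.

Associativity in $W$ says that $\alpha(Y[Y[a,r]b,t]w)$ is the expansion of $\Phi(e^{r+t},e^t)$, first in $r$ and then in $t$. Hence, for $f\in\mathcal F_\epsilon$,
$$F_\alpha(a*_fb,w)(z)=\operatorname{Res}_{y=z}f(y/z)\,\Phi(y,z)\frac{dy}y .$$
The integrand is single-valued in $y$. Write the residue as the integral over a circle of radius slightly larger than $|z|$, minus the integral over one slightly smaller. For $|z|<1$, the first two expansions give (1) for the left action. For $|z|>1$, the last two give (1) for the right action. ∎

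## 4. Proof of Theorem 2

Put $P_j=(-\partial_t)^jP/j!$. Separating the pole of $Z(s-t)$ in $\operatorname{Res}_sZ(s-t)Y[a,s]w$, expanded in nonnegative powers of $t$, gives
$$\sum_{n\ge0}\frac{(-t)^n}{n!}\,a*_{Z^{(n)}}w=Y[a,t]w-\sum_{j\ge0}P_j\,a[j]w .$$
So the first condition in (7) is equivalent to the following: $\delta S(a[0]w)=0$, and
$$S(Y[a,t]w)=\delta C+\sum_{j\ge0}S(a[j]w)P_j\tag{11}$$
for some series $C$ independent of $t$. If $\delta=1$, then necessarily $C=S(a*_Zw)$.

Let $F$ denote the right side of (11), and assume $\delta S(a[0]w)=0$. By (4),
$$F^\infty_{-k}-F^0_{-k}=\sum_j\frac{k^j}{j!}S(a[j]w),\qquad F^\infty_{-k}=\mu q^{-k}F^0_{-k},\qquad F^\infty_0=C\ \text{ if }\delta=1.\tag{12}$$
These equations determine all $F^\infty_{-k}$ and $F^0_{-k}$, because $1-\mu q^{-k}$ is invertible unless $k=0$ and $\mu=1$.

**Traces give one-point functions.** Let $S=S_{I,\psi}$, which has the form (6). Write $\langle x\rangle=\sum_\lambda\psi(x_{\lambda\lambda}q^{L_0-c/24})$, and consider the series
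$$\mu\langle J_k(a)I(w)\rangle,\qquad(-1)^{|a||w|}\langle I(w)J_k(a)\rangle .$$
They satisfy the first equation of (12), by (2) with $f=z^k$. They satisfy the second, by the trace property and $q^{L_0}J_k(a)=q^{-k}J_k(a)q^{L_0}$.

If $\delta=1$, taking $k=0$ shows that $S(a[0]w)=0$; in this case put $C=\langle J_0(a)I(w)\rangle$. By uniqueness, the two series are $F^\infty_{-k}$ and $F^0_{-k}$.

Now (2) and (9) give $S(a*_fw)=\operatorname{Res}_tfF$ for all $f\in\mathcal F_\epsilon$. Since $\mathcal F_\epsilon$ contains elements of every order at $t=0$, this proves (11). Taking $a=\tilde\omega$ gives
$$S(Dw)=\langle(L_0-c/24)I(w)\rangle=q\partial_qS(w).$$
So $S$ is a formal one-point function. It determines $\psi$, because $S_{\lambda,0}(w)=\psi(I(w)_{\lambda\lambda})$.

**Every one-point function is a trace.** Let $S$ satisfy (6) and (7). Its even and odd parts do too. A sum of two series of the form $S_{I,\psi}$ has this form again, by taking direct sums. So we may assume that $S$ has a definite parity.

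The exponents in (6) are bounded below independently of $w$. The coefficient of $q^n$ in $P_j$ has poles of order at most $n$ at $0$ and $\infty$. Hence (11) shows that **every $S_{\lambda,j}$ is rational**.

Put $\psi_\lambda=S_{\lambda,0}$, with $\psi_\lambda=0$ for $\lambda\notin\Sigma$. By (8), the second equation of (12) gives
$$(\psi_\lambda J_k(a))(w)=(-1)^{|a||w|}(J_k(a)\psi_{\lambda+k})(w).\tag{13}$$
For $a=\tilde\omega$ and $k=0$, equations (12) and (7) give $(L_0-\frac c{24})S=S(L_0-\frac c{24})=q\partial_qS$. Comparing coefficients,
$$S_{\lambda,j}=(L_0-\lambda)^j\psi_\lambda=\psi_\lambda(L_0-\lambda)^j,\tag{14}$$
and these vanish for $j\ge r$.

Let $M^\nu$ and $M^\nu_\circ$ be the left and right submodules of $\mathcal D$ generated by $\psi_\nu$. By Lemma 1(b), they are spanned by the vectors $J_k(a)\psi_\nu$ and $\psi_\nu J_k(a)$, which have weights $\nu-k$ and $\nu+k$. By (13), such a vector vanishes unless its weight lies in $\Sigma$. By (14), the nilpotent part of $L_0$ has $r$-th power zero on both modules.

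Let $N^\nu$ be the graded dual of $M^\nu_\circ$, a left module under the transposed operators. Then $M=\bigoplus_\nu M^\nu$ and $N=\bigoplus_\nu N^\nu$ lie in $\mathcal O_g$. If $S$ is odd, shift the parity of $M$.

Define $I$ diagonally in $\nu$ by
$$\big\langle\psi_\nu y,\ I(w)\,x\psi_\nu\big\rangle=(x\psi_\nu y)(w),$$
where $x$ and $y$ are linear combinations of products of modes. Since the two actions on $\mathcal D$ commute, the right side depends only on $x\psi_\nu$ and $\psi_\nu y$. Equation (10), applied to $x\psi_\nu y$, is exactly (2). So $I$ is an $h$-intertwining map.

For $x\in\mathcal X(I)$ put $\psi(x)=\sum_\lambda\langle\psi_\lambda,x\psi_\lambda\rangle$, using the generators of $M^\lambda_\circ$ and $M^\lambda$. The sum is finite and vanishes on off-diagonal summands. By (13), $\psi$ is a trace. By (14), $\psi(I(w)_{\lambda\lambda}(L_0-\lambda)^j)=S_{\lambda,j}(w)$. Hence $S=S_{I,\psi}$. ∎

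## 5. Projective generators

Call a vector of a $g$-module *lowest* if all $J_k(a)$ with $k>0$ kill it. We will deduce Theorem 1 from two conditions, which §7 verifies in the quasi-lisse case.

* **(F1)** There is a nonzero polynomial $p$ such that $p(L_0)$ kills all lowest vectors of all $g$-modules.
* **(F2)** The span of $C_2(W)$ and the $a_{(0)}w$ with $ga=ha=a$ has finite codimension in $W$.

In this section assume (F1), and put $\Sigma=p^{-1}(0)+\frac1T\mathbb N$.

**Lemma 3.** *Let $M$ be a $g$-module that is a sum of generalized $L_0$-eigenspaces, with weights bounded below. Then its weights lie in $\Sigma$, $(L_0-\lambda)^{\deg p}M_\lambda=0$, and $M$ is generated by the $M_\lambda$ with $p(\lambda)=0$.*

*Proof.* The locally nilpotent part $\mathsf n$ of $L_0$ commutes with all modes. Let $d_\lambda$ be the number of roots of $p$ in $\lambda-\frac1T\mathbb N$, counted with multiplicity. We show $\mathsf n^{d_\lambda}M_\lambda=0$ by induction along $\lambda+\frac1T\mathbb Z$.

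By induction, $\mathsf n^{d_{\lambda-1/T}}M_\lambda$ consists of lowest vectors. It is killed by $p(L_0)$, hence by $\mathsf n^{d_\lambda-d_{\lambda-1/T}}$. This proves the first two claims. For the third, every nonzero quotient of $M$ contains a nonzero lowest weight vector, whose weight is a root of $p$. ∎

**Proposition 4.** *Under (F1), part 1 of Theorem 1 holds, and $\phi\mapsto S_\phi$ is an isomorphism from $\operatorname{SLF}_B(E)$ onto the space of formal one-point functions.*

*Proof.* *The algebra.* For $\lambda,\nu\in\Sigma$, let $\mathcal A_{\lambda\nu}$ be the quotient of $V$ by the $b$ such that $Y_M(b,1)_{\lambda\nu}=0$ for all $M\in\mathcal O_g$. Let $\mathcal X_{\lambda\nu}$ be the quotient of $W$ by the $w$ such that $I(w)_{\lambda\nu}=0$ for all $h$-intertwining maps $I$.

By Lemma 3, the functions in Lemma 1(a) can be chosen once for all modules and all $I$. So composition of operators makes $\mathcal A=\bigoplus\mathcal A_{\lambda\nu}$ an associative superalgebra and $\mathcal X=\bigoplus\mathcal X_{\lambda\nu}$ an $\mathcal A$-bimodule. The classes $e_\lambda\in\mathcal A_{\lambda\lambda}$ of $\mathbf 1$ are orthogonal idempotents.

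Each matrix entry of (1) is a finite identity in $\mathcal A$, and so is $(L_0-\lambda)^{\deg p}e_\lambda=0$. Hence $\mathcal O_g$ is the category of $\mathcal A$-supermodules $M$ with $M=\bigoplus e_\lambda M$. Let $e=\sum_{p(\lambda)=0}e_\lambda$. By Lemma 3, $\mathcal Ae$ is a projective generator.

*Universal intertwining maps.* Each entry of (2) is an identity in $\mathcal X$. So $m\mapsto[w]_{\lambda\nu}\otimes m$ defines an $h$-intertwining map from $M$ to $\mathcal X\otimes_{\mathcal A}M$. Any other such map $I$ factors through it uniquely, by $[w]_{\lambda\nu}\otimes m\mapsto I(w)_{\lambda\nu}m$. Thus
$$W\boxtimes_hM=\mathcal X\otimes_{\mathcal A}M .$$

Suppose $W=V$ and $h=1$, and put $w=\mathbf 1$ in (2). Taking $f=z^k$ shows that $I(\mathbf 1)$ commutes with all modes. In particular it preserves weights and is a module map. Taking $f=z^\epsilon/(z-1)$ then gives $I(a)=I(\mathbf 1)Y_M(a,1)$. So $Y_M(-,1)$ is universal.

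*Traces.* A trace of any $I$ pulls back to a functional on $\mathcal X/[\mathcal A,\mathcal X]$. For the universal map from $M=\mathcal A$ we have $\mathcal X(I)=\mathcal X$. So Theorem 2 identifies the formal one-point functions with $(\mathcal X/[\mathcal A,\mathcal X])^*$.

Let $G$ be any projective generator and $G^\vee=\operatorname{Hom}_{\mathcal A}(G,\mathcal A)$. Morita theory for rings with local units [ÁM] says that the natural maps
$$G\otimes_BG^\vee\to\mathcal A,\qquad G^\vee\otimes_{\mathcal A}N\to\operatorname{Hom}_{\mathcal A}(G,N)$$
are isomorphisms. For $N=\mathcal X\otimes_{\mathcal A}G$ we get
$$N=G\otimes_BE,\qquad\mathcal X=N\otimes_BG^\vee,\qquad E=G^\vee\otimes_{\mathcal A}N .$$
The flip $n\otimes\xi\mapsto(-1)^{|n||\xi|}\xi\otimes n$ exchanges the tensor product relations with the supercommutator relations. It therefore induces an isomorphism
$$\mathcal X/[\mathcal A,\mathcal X]\cong E/[B,E].\tag{15}$$

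Write $e_\lambda=\sum_iu_i\otimes\xi_i$, a finite sum with $u_i\in G_\lambda$ and $|\xi_i|=|u_i|$. The $u_i$ and the maps $\alpha_i(m)=\xi_i\otimes m\in B$ form a dual basis of $G_\lambda$. So $G_\lambda$ is finitely generated and projective over $B$.

For $x\in\mathcal X_{\lambda\lambda}$ we have $x=\sum_ixu_i\otimes\xi_i$. Its image under (15) is $\sum_i(-1)^{|u_i|(|x|+1)}\xi_i\otimes xu_i$. Applying $\phi$ gives (3). ∎

## 6. From formal series to conformal blocks

**Proposition 5.** *Under (F2), every formal one-point function converges absolutely for all $\tau$. Evaluation at any $\tau_0$ is an isomorphism from the space of formal one-point functions onto $\operatorname{Bl}_{\tau_0}(W;g,h)$, and this space is finite-dimensional.*

*Proof.* Let $\mathcal R\subset W\otimes\mathcal K$ be the $\mathcal K$-submodule generated by the $a*_fw$ with $f$ basic. Congruences below are modulo $\mathcal R$.

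*Finite generation.* Choose weight vectors $w_1,\dots,w_d$ spanning a complement of the subspace in (F2). Up to terms of lower weight, $a*_{Z'}w$ equals $-a_{(-2)}w$ and $a*_1w$ equals $a_{(0)}w$. By induction on weight, the $w_i$ generate $(W\otimes\mathcal K)/\mathcal R$.

*The operator $\nabla=q\partial_q+D$ preserves $\mathcal R$.* Let $f$ be basic. The commutator formula and the identity $(L[-1]a)*_f=-a*_{f'}$ give
$$\nabla(a*_fw)=a*_f(Dw)+a*_{\hat f-\zeta'f}\,w+\sum_{j\ge1}\frac1{j!}(\tilde\omega[j]a)*_{\zeta^{(j)}f}\,w,\qquad\hat f=q\partial_qf-\zeta f'.$$
Differentiating $f(t+2\pi i\tau)=\mu f(t)$ in $\tau$ gives $(q\partial_qf)(t+2\pi i\tau)=\mu(q\partial_qf-f')(t)$. Together with $\zeta(t+2\pi i\tau)=\zeta(t)-1$, this shows that $\hat f$ is a test function. So is $\zeta^{(j)}f$ for $j\geq1$.

These functions have Laurent coefficients in $\mathcal K$, so they are $\mathcal K$-combinations of basic ones. Hence $\nabla\mathcal R\subset\mathcal R$.

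*Convergence and injectivity.* Write $Dw_i\equiv\sum_j\Omega_{ij}w_j$ with $\Omega_{ij}\in\mathcal K$. A formal one-point function $S$ is determined by the vector $s=(S(w_i))_i$, which solves
$$q\partial_qs=\Omega s.\tag{16}$$
In the variable $q^{1/T}$, this system has a singularity of the first kind at $0$ and no other singularity in the unit disc. By the classical theory [CL, Ch. 4], all its formal logarithmic solutions converge on the punctured disc, and all its solutions are such series.

Each $S(w)$ is a $\mathcal K$-combination of the $s_i$. So $S$ converges, and its values are conformal blocks. Evaluation at $\tau_0$ is injective by uniqueness for (16).

*Surjectivity.* Let $\chi$ be a block at $\tau_0$, and solve (16) with $s_i(\tau_0)=\chi(w_i)$. For $x\equiv\sum_ik_iw_i$ with $k\in\mathcal K^d$, we wish to set $S(x)=k\cdot s$. Put $\dot k=q\partial_qk+k\Omega$. Then
$$\nabla x\equiv\sum_i\dot k_iw_i,\qquad q\partial_q(k\cdot s)=\dot k\cdot s .$$

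If $x\equiv0$, then $\nabla^nx\equiv0$ for all $n$. Since $\chi$ kills $\mathcal R$ at $\tau_0$, all derivatives of $k\cdot s$ vanish at $\tau_0$, so $k\cdot s=0$. Thus $S$ is well defined. It has the form (6), satisfies (7), and equals $\chi$ at $\tau_0$. ∎

Propositions 4 and 5 prove parts 1 and 2 of Theorem 1 under (F1) and (F2).

**Modular invariance.** By uniqueness for (16), the $S_\phi$ are exactly the holomorphic families of blocks that satisfy $q\partial_qS=S\circ D$. Let $S$ be such a family for $(g^{\gamma_4}h^{\gamma_3},g^{\gamma_2}h^{\gamma_1})$, and put $\tilde S(w,\tau)=S(\varrho^{-L[0]}w,\gamma\tau)$. This makes sense because $L[0]$ is locally finite. We have
$$\varrho^{-L[0]}Y[a,t]\varrho^{L[0]}=Y[\varrho^{-L[0]}a,t/\varrho].$$
If $f(t)$ is a test function for $(g,h)$ at $\tau$, then $f(\varrho t)$ is one for $(g^{\gamma_4}h^{\gamma_3},g^{\gamma_2}h^{\gamma_1})$ at $\gamma\tau$. So $\tilde S$ is a family of blocks for $(g,h)$.

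By (5), the function $\zeta_{\gamma\tau}(t/\varrho)-\varrho\zeta_\tau(t)-\frac{\gamma_3}{2\pi i}t$ is entire and $\Lambda$-periodic, hence constant in $t$. Therefore
$$\varrho^{L[0]}D_{\gamma\tau}\varrho^{-L[0]}=\varrho^2D_\tau+\frac{\gamma_3\varrho}{2\pi i}L[0]+(\text{scalar})\,L[-1].$$
Blocks kill $L[-1]W$, and $d(\gamma\tau)/d\tau=\varrho^{-2}$. In $q\partial_q\tilde S$, the $L[0]$ term cancels the derivative of $\varrho^{-L[0]}$. Hence $q\partial_q\tilde S=\tilde S\circ D_\tau$, which proves part 3.

## 7. Quasi-lisse algebras satisfy (F1) and (F2)

Let $V$ be quasi-lisse and $W$ finitely strongly generated. For a finite group $\Gamma$ of automorphisms, let $Q_\Gamma$ be the even $\Gamma$-invariant part of $R_V$. It is a finitely generated commutative Poisson algebra over which $R_V$ is finite. It has finitely many symplectic leaves, since this property passes to quotients by finite groups [ES, §1].

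We use the following theorem of Etingof and Schedler [ES, Theorem 1.1], which also covers nonreduced schemes, as explained there:

> If $Q$ is a finitely generated Poisson algebra with finitely many symplectic leaves and $N$ is a finitely generated Poisson $Q$-module, then $N/\{Q,N\}$ is finite-dimensional.

Taking $Q=Q_{\langle g,h\rangle}$ and $N=W/C_2(W)$ gives (F2), as in [AK, Li2].

For (F1) we need a lemma. It is related to Losev's finiteness theorem for prime ideals in the appendix to [ES].

**Lemma 6.** *A finitely generated commutative Poisson algebra $Q$ with finitely many symplectic leaves has finite-dimensional Poisson centre.*

*Proof.* Poisson quotients of $Q$ also have finitely many leaves. By Noetherian induction, assume $Q\neq0$ and that the claim holds for all proper Poisson quotients.

Let $\mathfrak p$ be a maximal associated prime of $Q$. In characteristic zero, associated primes are stable under derivations [Se]. So $\mathfrak p$ and $\mathfrak a=\operatorname{Ann}\mathfrak p\ne0$ are Poisson ideals. By maximality, $\mathfrak a$ is torsion-free over $Q/\mathfrak p$. Since $\operatorname{Spec}Q/\mathfrak p$ has a dense leaf, the field $K=\operatorname{Frac}(Q/\mathfrak p)$ has Poisson centre $\mathbb C$.

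We claim that $\mathbb C$-linearly independent Poisson central elements $x_i\in\mathfrak a$ remain independent over $K$. Otherwise take a shortest relation $x_1+\sum_{i>1}k_ix_i=0$ in $\mathfrak a\otimes K$. Applying $\{a,-\}$ gives a shorter relation, so $\{a,k_i\}=0$ for all $a\in Q$. Then all $k_i$ lie in $\mathbb C$, a contradiction.

So the Poisson centre of $Q$ meets $\mathfrak a$ in a finite-dimensional space. Its image in $Q/\mathfrak a$ is finite-dimensional by induction. ∎

Let $A$ be the even $g$-invariant part of $V$, modulo those $v$ for which $J_0(v)$ kills all lowest vectors of all $g$-modules. Apply (1) with $l=0$ to lowest vectors, using $f=z/(z-1)$, $f=1$ and $f=z^\epsilon/(z-1)^2$. On such vectors we get
$$J_0(a)J_0(b)=J_0(a_{(-1)}b+\cdots),\quad[J_0(a),J_0(b)]=J_0(a_{(0)}b+\cdots),\quad J_0(a_{(-2)}b+\cdots)=0,$$
where the dots denote terms of lower weight. In the first two identities $a,b$ are even and $g$-invariant. The third holds for all homogeneous $a,b$ of definite weights.

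Thus $A$ is an associative algebra with a weight filtration that is exhaustive and bounded below, and $\operatorname{gr}A$ is a Poisson quotient of $Q_{\langle g\rangle}$. Symbols of central elements of $A$ are Poisson central. By Lemma 6, the centre of $A$ is finite-dimensional.

The class of $\omega$ is central, so it satisfies a nonzero polynomial. This is (F1), and **Theorem 1 is proved.** ∎

## 8. Consequences

**The $C_2$-cofinite case.** An $\mathbb N$-graded $C_2$-cofinite VOA is quasi-lisse. Its finitely generated positive-energy modules are exactly the grading-restricted generalized modules [M, H1]. In particular each $\mathcal Ae_\lambda$ is grading-restricted. A projective generator in the sense of [GZ] is therefore a summand of a finite sum of modules $\mathcal Ae_\lambda$, and it generates $\mathcal Ae$. So it is a projective generator in our sense. Theorem 1 with $W=V$ and $g=h=1$ recovers the theorem of [GZ].

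**Computing blocks from Zhu's algebra.** The next statement needs neither semisimplicity nor finite dimensionality of Zhu's algebra $A(V)$.

**Corollary 7.** *Let $V$ be a quasi-lisse VOA such that no two eigenvalues of $[\omega]$ on $A(V)$ differ by a nonzero integer. Then $\operatorname{Bl}_\tau(V;1,1)\cong\operatorname{SLF}(A(V))$ for all $\tau$.*

*Proof.* By [Z], $A(V)$ acts on lowest vectors, and every $A(V)$-module is the top of an $\mathbb N$-graded module that it generates. Hence $A=A(V)$. Take for $p$ the minimal polynomial of $[\omega]$.

By Lemma 3 and the hypothesis, the lowest vectors of $M\in\mathcal O_1$ form the space $eM$. Moreover $\mathcal A_{\lambda\nu}=0$ for distinct roots $\lambda,\nu$ of $p$, and each $e_\lambda$ acts on $eM$ as a fixed polynomial in $L_0$. So $e\mathcal Ae\cong A(V)$. Apply Theorem 1 with $G=\mathcal Ae$. ∎

**Infinite-dimensional weight spaces are necessary.** The VOA $V=L_{-2}(\mathfrak{so}_8)$ is quasi-lisse and is its own only simple ordinary module [AM, P]. It has $c=-14$, and its character is
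$$\chi=\frac{q\partial_qE_4}{240\,\eta^{10}}$$
by [AK]. Hence $\chi(-1/\tau)$ is a nonzero multiple of
$$\frac{4E_4+(\log q)\,q\partial_qE_4}{\eta^{10}}=4q^{-5/12}+\cdots .$$

Every weight of a grading-restricted module occurs in a simple subquotient, and so lies in $\mathbb N$. Pseudo-$q$-traces over such modules therefore have exponents in $\frac7{12}+\mathbb N$, and none of them equals $\chi(-1/\tau)$. By Theorem 1, however, $\chi(-1/\tau)=S_\phi(\mathbf 1,\tau)$ for a symmetric linear functional $\phi$ on $\operatorname{End}_V(G)^{\rm op}$. It follows that $G$ has an infinite-dimensional weight space and that $L_0$ is not diagonalizable on $G$.
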